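\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof.} }{\hfill$\blacksquare$\medskip}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ext}{Ext}

\title{On the strong chromatic number of graphs\\ of large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong chromatic number $\chi_S(G)$ is the least $k$ such that, however the
vertices of $G$ (padded with isolated vertices) are divided into blocks of size
$k$, some proper $k$-coloring uses every color on every block. It is conjectured
that $\chi_S(G)\le 2\Delta$ for graphs of maximum degree $\Delta$, which would be
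sharp. Axenovich and Martin proved this for $n$-vertex graphs with
$\Delta\ge n/6$.

We prove the conjecture for $\Delta\ge C\sqrt n$, where $C$ is an absolute
constant. For all large $\Delta$ and arbitrary $n$, we prove that
$\chi_S(G)\le 2\Delta+2$, and that $\chi_S(G)\le 2\Delta$ unless almost $\Delta$
vertices have exactly the same neighborhood.
\end{abstract}

\section{Introduction}

Given a graph $G$ on $n$ vertices, add $k\lceil n/k\rceil-n$ isolated vertices and
divide the vertex set into {\bf blocks} of size $k$. A {\bf strong coloring} is a
proper $k$-coloring in which every block receives all $k$ colors. If one exists
for every choice of blocks, then $G$ is {\bf strongly $k$-colorable}. Fellows
\cite{F} showed that this property is preserved when $k$ increases. The least such
$k$ is the {\bf strong chromatic number} $\chi_S(G)$.

Fleischner and Stiebitz \cite{FS} solved the cycle plus triangles problem by
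showing that $C_{3m}$ is strongly $3$-colorable. For graphs of maximum degree
$\Delta$, Alon \cite{A} proved $\chi_S(G)=O(\Delta)$, and Haxell obtained the
bounds $3\Delta-1$ \cite{H1} and $(11/4+o(1))\Delta$ \cite{H2}. The conjectured
bound is $2\Delta$, and its fractional version is a theorem of Aharoni, Berger and
Ziv \cite{ABZ}. Axenovich and Martin \cite{AM}, and independently Johansson,
Johansson and Markstr\"om \cite{JJM}, proved the conjecture for $\Delta\ge n/6$.
Lo and Sanhueza-Matamala \cite{LS} proved the bound $(2+o(1))\Delta$ when $\Delta$
is linear in $n$. In a different direction, Zhang \cite{Z} recently showed that
blocks of size $(1+o(1))\Delta$ suffice if each vertex has $o(\Delta)$ neighbors
in each block.

Following \cite{AM}, let $f(\Delta,n)$ be the largest strong chromatic number of
an $n$-vertex graph with maximum degree $\Delta$. It is known that
$f(\Delta,n)\ge2\Delta$ for $\Delta\le n/2$. Our main result determines
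$f(\Delta,n)$ exactly down to $\Delta$ of order $\sqrt n$, and to within $2$ for
all large $\Delta$.

\begin{theorem}\label{main}
There are constants $\Delta_0$ and $C$ such that the following holds for
$\Delta\ge\Delta_0$ and every $n$-vertex graph $G$ with maximum degree at most
$\Delta$.
\begin{enumerate}
\item[(1)] $\chi_S(G)\le 2\Delta+2$.
\item[(2)] $\chi_S(G)\le 2\Delta$ if $\Delta\ge C\sqrt n$. The same bound holds,
for any $n$, if no $0.99\Delta$ vertices of degree $\Delta$ have the same
neighborhood.
\item[(3)] $\chi_S(G)\le 2\Delta-\Delta^{1/3}$ if $G$ contains no $K_{m,m}$ with
$m\ge\Delta-3\Delta^{0.6}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There are constants $\Delta_0$ and $C$ such that $f(\Delta,n)=2\Delta$ for
$C\sqrt n\le\Delta\le n/2$, and $2\Delta\le f(\Delta,n)\le2\Delta+2$ for
$\Delta_0\le\Delta\le n/2$.
\end{corollary}

Part (3) is a stability statement. Results of this kind for a single independent
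transversal were obtained by Haxell and Wdowinski \cite{HW}.

\section{Proof of Theorem \ref{main}}

The lower bound in Corollary \ref{cor} is from \cite{AM}: if the sides of
$K_{\Delta,\Delta}$ lie in two blocks, then its vertices need $2\Delta$ different
colors. So only the upper bounds have to be proved.

We divide the colors into three groups, each of size one less than a prime, and
divide every block accordingly. Section \ref{s:ess} gives an algebraic condition
under which such a part can be colored, and Section \ref{s:crit} describes the
minimal graphs that violate it. Sections \ref{s:round} and \ref{s:split} construct
the three parts, and Section \ref{s:cases} checks that they contain none of these
graphs.

Several of the tools are borrowed. The graph polynomial was used for coloring by
Alon and Tarsi \cite{AT} and for strong coloring in \cite{FS}. The special role of
the order $p-1$ is familiar from Glynn's work on Latin squares \cite{G}, and our
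essential invariants are the non-negligible ones in the sense of the fusion
category of $SL_2$ \cite{GM}. Splitting the blocks by the Local Lemma goes back to
\cite{A}. Our rounding combines the method of Beck and Fiala \cite{BF} with
dependent rounding \cite{GKPS}.

We write $u\sim v$ if $u$ and $v$ are adjacent. For a function $w$ and a set $S$,
we write $w(S)=\sum_{e\in S}w(e)$.

\subsection{Essential graphs}\label{s:ess}

Let $p$ be an odd prime, let $\kappa=p-1$, and let $\K$ be an algebraically closed
field of characteristic $p$. Modules and homomorphisms refer to the algebraic
group $SL_2(\K)$, and $\nabla_s$ is the module of binary forms of degree $s$. We
use three standard facts on tilting modules \cite[II.4 and II.E]{J}:
\begin{itemize}
\item $\nabla_s$ is tilting for $s\le\kappa$;
\item direct sums, direct summands and tensor products of tilting modules are
tilting;
\item $\Ext^i(T,T')=0$ if $T,T'$ are tilting and $i\ge1$.
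\end{itemize}

Give each vertex $v$ two variables $v_1,v_2$, and put $[uv]=u_1v_2-u_2v_1$. A
polynomial that is homogeneous of degree $s_v$ in the variables of each $v$ is an
element of $\bigotimes_v\nabla_{s_v}$. Call it {\bf essential} if it is invariant
and some homomorphism to $\K$ does not vanish on it. Split injections preserve
this property. Also, an invariant with an essential homomorphic image is itself
essential.

A loopless multigraph $H$ is {\bf essential} if $f_H=\prod_{uv\in E(H)}[uv]$ is
essential (the sign of $f_H$ is irrelevant). Edgeless graphs are essential, and so
are subgraphs and disjoint unions of essential graphs.

\begin{lemma}\label{star}
Let $\phi$ be essential and alternating in a nonempty set $X$ of vertices. Suppose
that $\phi$ has degree $s$ at each vertex of $X$ and degree $r$ at a vertex
$z\notin X$. If $r+s+2\le\kappa$, then $\phi\prod_{x\in X}[zx]$ is essential.
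\end{lemma}

\begin{proof}
Let $m=|X|$. As $\phi\ne0$, we have $m\le s+1<p$, so the exterior powers below are
direct summands of tensor powers. Consider
$$0\to\nabla_r\otimes\Lambda^m\nabla_s\to\nabla_{r+m}\otimes\Lambda^m\nabla_{s+1}
\to\nabla_{r+s+2}\otimes\Lambda^{m-1}\nabla_s\to0 .$$
The first map multiplies by $\prod_{x\in X}[zx]$. The second substitutes $z$ for
a fixed $x_0\in X$ and divides by $\prod_{x\ne x_0}[zx]$. An alternating
polynomial that vanishes at $x_0=z$ is divisible by every $[zx]$, so the sequence
is exact in the middle. It is exact on the right because
$$(r+m+1)\tbinom{s+2}{m}-(r+1)\tbinom{s+1}{m}=(r+s+3)\tbinom{s+1}{m-1}.$$
Both end terms are tilting, so the sequence splits.
\end{proof}

The case $|X|=1$ gives the {\bf degree rule}: if $H-uv$ is essential and
$\deg_H(u)+\deg_H(v)\le\kappa$, then $H$ is essential. The case $r=0$ shows, by
induction, that $K_m$ is essential for $m\le\kappa$.

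\begin{lemma}\label{match}
Let $H^+$ be a simple graph with maximum degree at most $2\kappa/3$, and let $H$
be a maximal essential subgraph. Then $E(H^+)\setminus E(H)$ is a matching.
\end{lemma}

\begin{proof}
Suppose that $uv$ and $uw$ are both missing, and let $a,b,c$ be the degrees of
$u,v,w$ in $H$. Put $N=a+b+c+4\le2\kappa$ and
$\nabla_{a,b,c}=\nabla_a\otimes\nabla_b\otimes\nabla_c$. Consider
$$0\to\nabla_{a,b,c}\to\nabla_{a+1,b+1,c}\oplus\nabla_{a+1,b,c+1}\to
\nabla_{a+2,b+1,c+1}\to\nabla_N\to0,$$
with the maps $\phi\mapsto([uv]\phi,[uw]\phi)$,
$(\alpha,\beta)\mapsto[uw]\alpha-[uv]\beta$, and restriction to $u=v=w$. It is
exact, since $[uv]$ and $[uw]$ are coprime, the last map is onto, and the
alternating sum of the dimensions is zero. Its first three terms are tilting.

Write $N=N_1+N_2$ with $1\le N_1,N_2\le\kappa$. Then $\nabla_N$ is the quotient of
$\nabla_{N_1}\otimes\nabla_{N_2}$ by $\nabla_{N_1-1}\otimes\nabla_{N_2-1}$, and
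both of these are tilting. Hence the cokernel $Q$ of the first map satisfies
$\Ext^1(Q,T)=\Ext^2(\nabla_N,T)=0$ for tilting $T$. So the first map splits, and
one of $[uv]f_H$, $[uw]f_H$ is essential. This contradicts maximality.
\end{proof}

\begin{lemma}\label{color}
Let $H$ be essential with maximum degree less than $\kappa$. Then $H$ has a strong
coloring for every partition of $V(H)$ into blocks of size $\kappa$.
\end{lemma}

\begin{proof}
Give each vertex $v$ a new partner $\bar v$, and let
$g=f_H\prod_v[v\bar v]^{\kappa-1-\deg v}$. The operator
$\partial_{v_1}\partial_{\bar v_2}-\partial_{v_2}\partial_{\bar v_1}$ is a
homomorphism. If $h$ has degree $s$ at $v$ and does not involve $\bar v$, it sends
$h[v\bar v]^a$ to $a(s+a+1)h[v\bar v]^{a-1}$. The constant is nonzero for
$1\le a\le\kappa-1-s$. Thus $f_H$ is a homomorphic image of $g$, and $g$ is
essential.

We have $g\in M\otimes M'$, where $M=\nabla_{\kappa-1}^{\otimes|V(H)|}$ and $M'$
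accounts for the partners. Let $\Alt$ antisymmetrize within each block. As
$\kappa!\ne0$ in $\K$, it is a nonzero multiple of a projection of $M$ onto the
line spanned by $D=\prod[uv]$, the product over all pairs in a common block.

Restrict to the subgroup $\mathbb Z_p$ generated by
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then
$\nabla_{\kappa-1}$ is a Jordan block of size $p-1$, whose tensor square is $\K$
plus a free module. Since $|V(H)|$ is even, $M$ is also $\K$ plus a free module.
By the Krull--Schmidt theorem $\ker\Alt$ is free, and so is
$(\ker\Alt)\otimes M'$. A fixed vector of a free module is a sum of the $p$
translates of a vector, so every invariant functional kills it. Therefore
$\Alt g\ne0$, that is, $\Alt g=D\otimes g'$ with $g'\ne0$.

Now substitute $(i,1)$ for the $i$th vertex of each block, $1\le i\le\kappa$. Then
$D\ne0$, so some term of $\Alt g$ is nonzero. The corresponding permutations of
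the blocks make $f_H$ nonzero, and so define a strong coloring.
\end{proof}

\subsection{Critical graphs}\label{s:crit}

Let $\kappa$ be large and put $d=\kappa/2$. A simple graph without isolated
vertices is {\bf critical} if it is not essential but all its proper subgraphs
are. By the degree rule,
\begin{equation}\label{ore}
\deg(u)+\deg(v)>\kappa\quad\mbox{for every edge $uv$ of a critical graph.}
\end{equation}
Fix a sufficiently small absolute constant $\eps>0$. Two vertex sets $A,B$, not
necessarily disjoint, form a {\bf dense pair} if $|A|,|B|\le(1+\eps)d$ and at
least $(1-10\eps)d^2$ pairs in $A\times B$ are adjacent.

\begin{lemma}\label{dense}
Let $H$ be critical with maximum degree at most $(1+\eps)d$, and let $(A,B)$ be a
dense pair in $H$. Then $H$ contains a complete bipartite graph with sides $A',B'$
such that $|A'|+|B'|>\kappa$, each vertex of $A'$ has at least $d/2$ neighbors in
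$B$, and each vertex of $B'$ has at least $d/2$ neighbors in $A$.
\end{lemma}

\begin{proof}
Suppose not. Write $X\approx Y$ if $|X\triangle Y|=O(\sqrt\eps d)$. Discard from
each of $A,B$ the $O(\sqrt\eps d)$ vertices with more than $\sqrt\eps d$
non-neighbors in the other. Then $|A|,|B|=d\pm O(\sqrt\eps d)$, and
$N(a)\approx B$, $N(b)\approx A$ for all $a\in A$, $b\in B$. Let
$\hat A\supseteq A$ consist of all vertices with at most $d/20$ non-neighbors in
$B$, and define $\hat B$ symmetrically. Counting edges gives $\hat A\approx A$ and
$\hat B\approx B$.

We first define an essential graph $F$ on $\hat A\cup\hat B$ that contains every
edge of $H$ between $\hat A$ and $\hat B$. If $\hat A$ meets $\hat B$, then the
degree bound forces $A$ to meet $B$, so $A\approx B$. In this case replace $B$ by
$A$, so that $\hat A=\hat B$. Let $F$ be the complete graph on $\hat A$, and put
$M_0=\emptyset$.

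If $\hat A$ and $\hat B$ are disjoint, then our assumption and K\"onig's theorem
give a matching $M_0$ of non-edges between them with
$|M_0|=\max\{0,|\hat A|+|\hat B|-\kappa\}=O(\sqrt\eps d)$. Let
$F=K_{\hat A,\hat B}-M_0$. To see that $F$ is essential, delete $|M_0|$ vertices
from $K_{\hat A,\hat B}$. What remains is essential by the degree rule. By Lemma
\ref{match} it extends to an essential graph that misses only a matching of size
at most $|M_0|$, and this graph contains a copy of $F$.

Let $H'$ be minimal among the non-essential graphs with
$F\subseteq H'\subseteq H\cup F$. Some edge $zw\in E(H')\setminus E(F)$ has
$z\in V(F)$, since otherwise $H'$ is the disjoint union of $F$ and a proper
subgraph of $H$. Choose it with $z\in A\cup B$ if possible. By symmetry
$z\in\hat A$, and then $w\notin\hat B$. Put $P=N_{H'}(z)\setminus\hat B$.

If $z\in A$, then $|P|=O(\sqrt\eps d)$, while $w$ has more than $d/20$
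non-neighbors in $A$. Otherwise $|P|\le d/10$ and $w$ has no $H'$-neighbor in $A$.
In both cases we can choose a set
$Z\subseteq A\setminus(P\cup\{z\}\cup V(M_0))$ of $|P|$ vertices that are not
adjacent to $w$ in $H'$.

Let $H^+$ be $H'$ together with all edges between $Z$ and $P$. Extend $H'-zw$ to a
maximal essential subgraph $H_1$ of $H^+$. Here and in the next step all degrees
are at most $(1.15+O(\sqrt\eps))d$, so Lemma \ref{match} applies. The missing
edges form a matching. It contains $zw$, and its other edges join $Z$ to
$P\setminus\{w\}$. Hence it avoids some $z'\in Z$, and $z'$ is adjacent in $H_1$
to all of $N_{H'}(z)\setminus\{z'\}$.

Now add to $H^+$ all edges from $z$ to $N_{H'}(z')\setminus\{z\}$, and extend
$H_1$ to a maximal essential subgraph $H_2$. The edge $zw$ is still missing, so no
other edge at $z$ is missing. Since $w\notin N_{H'}(z')$, interchanging $z$ and
$z'$ maps $H'$ into $H_2$. Thus $H'$ is essential, a contradiction.
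\end{proof}

\begin{lemma}\label{sparse}
Put $\beta=\eps/10$ and $\delta=\beta^2/100$. Let $H$ be critical with maximum
degree at most $d+\kappa^{0.6}$ and with no dense pair. Then some vertex $v$ starts
at least $\delta\kappa^2$ walks $vzu$ in which $v$ and $u$ have fewer than
$\kappa^{0.99}$ common neighbors.
\end{lemma}

\begin{proof}
Suppose not. Put $j=\kappa^{0.6}$. By (\ref{ore}), all degrees lie in $[d-j,d+j]$.
For any vertex, at most $\kappa^{1.01}$ vertices share $\kappa^{0.99}$ or more
neighbors with it. We shall remove a small set $Z$, antisymmetrize over a set $X$,
and then put $Z$ back by Lemma \ref{star}.

\medskip\noindent{\it Choosing $X$ and $Z$.}
Fix a vertex $v$. Let $Y=N(v)$, and let $S$ be the set of vertices that share at
least $\kappa^{0.99}$ neighbors with $v$. There are fewer than $\delta\kappa^2$
adjacent pairs in $Y\times(V(H)\setminus S)$. Repeatedly delete from $Y$ a vertex
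with more than $\beta d$ neighbors outside $S$, or from $S$ a vertex with fewer
than $\kappa^{0.95}$ neighbors in $Y$. Deletions from $S$ create at most
$\kappa^{1.96}$ such pairs in total, and each deletion from $Y$ destroys more than
$\beta d$. So the process ends with $|Y|\ge d/2$.

Let $T$ be the set of vertices with at least $\kappa^{0.9}$ neighbors in $S$, so
that $|T|\le\kappa^{1.11}$. Let $S'$ consist of the vertices of $S$ with at most
$\beta d$ neighbors outside $T$. A vertex $z\in Y$ starts at most
$\delta\kappa^2+\kappa^{1.91}$ walks $zyw$ with $y\in S$ and $w\notin T$. Hence
$z$ has at most $\beta d$ neighbors in $S\setminus S'$, and at least $(1-3\beta)d$
in $S'$.

Call two vertices {\bf close} if they have at least $(1-\eps)d$ common neighbors.
Each vertex is close to fewer than $(1-\eps)d$ vertices, since otherwise that many
of them form a dense pair with its neighborhood. Choose disjoint sets
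$X\subseteq S'$ and $Z\subseteq Y$ at random, with inclusion probabilities
$\xi=\kappa^{-0.2}$ and $\kappa^{-0.3}$. By the Chernoff bound we may assume that
\begin{itemize}
\item $|X|\le2\kappa^{0.81}$ and $1\le|Z|\le\kappa^{0.7}$;
\item each $z\in Z$ has at least $(1-4\beta)\xi d$ neighbors in $X$;
\item each $x\in X$ is close to at most $g=\lfloor(1-8\beta)\xi d\rfloor$ vertices
of $X$;
\item each vertex of $S$ has at least $2j$ neighbors in $Z$.
\end{itemize}

\noindent{\it Antisymmetrizing.}
Let $D=(S\cup T)\setminus(X\cup Z)$. If $x,x'\in X$ are not close, then $x'$ has
at least $8\beta d$ neighbors in $D\setminus N(x)$. For each $x\in X$ in turn,
sample $\lceil\kappa^{0.12}\rceil$ unused vertices of $D$ and let $W_x$ consist of
those outside $N(x)$. Only $o(d)$ vertices are used in all, and
$|D|\le2\kappa^{1.11}$. So with high probability every $x'\in X$ that is not close
to $x$ has a neighbor in $W_x$.

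Form $H_1$ from $H$ as follows. Delete all edges that meet $Z$, and all edges that
meet $D$ but not $X$. For each $x\in X$, add to $W_x$ a new vertex joined to the
vertices of $X\setminus\{x\}$ close to $x$. Finally add pendant edges so that each
vertex of $X$ has degree $\lfloor d+j\rfloor+g$. Now $x$ is the only vertex of $X$
with no neighbor in $W_x$.

Let $\phi=\Alt_Xf_{H_1}$ be the antisymmetrization over $X$. Identify all vertices
of $W_x$ with $x$, for every $x\in X$. This is a homomorphism, and it kills each
term of $\phi$ that comes from a non-identity permutation. So it maps $\phi$ to
$\pm f_{H^*}$, where $H^*$ is the loopless multigraph obtained from $H_1$ by these
identifications.

In $H^*$ the vertices of $X$ have degree at most $d+o(d)$, while the pendant
vertices and the remaining vertices of $D$ have degree $o(d)$. Delete the edges at
the latter vertices. The vertices of $X$ then have degree at most $\beta d+o(d)$;
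delete their edges too. Each edge had degree sum at most $\kappa$ when it was
deleted, and a proper subgraph of $H$ is left. By the degree rule $H^*$ is
essential, and hence so is $\phi$.

\medskip\noindent{\it Restoring the edges.}
Multiply $\phi$ by $[ab]$ for each edge $ab\in E(H)\setminus E(H_1)$ that avoids
$X$. Take first the edges that avoid $S\cup Z$, then the others that avoid $Z$,
and then the rest. At each step one end of $ab$ still lacks at least $2j$ of its
edges in $H$, namely those going to $S\setminus X$, to $Z$, or to $X$,
respectively. So the degree sum is at most $2(d+j)-2j=\kappa$. By Lemma \ref{star}
the polynomial stays essential, and it stays alternating in $X$.

Lastly multiply by $\prod_{x\in X}[zx]$ for each $z\in Z$ in turn. Lemma
\ref{star} applies, since
$$r+s+2\le\big(d+j-(1-4\beta)\xi d\big)+\big(d+j+g+|Z|\big)+2\le\kappa .$$
The result is $\pm\Alt_Xf_{H_2}$ for a graph $H_2\supseteq H$. Thus $H_2$ and $H$
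are essential, a contradiction.
\end{proof}

\subsection{A rounding lemma}\label{s:round}

From now on $\Delta$ is large and $\ell=\log\Delta$. A probability is {\bf tiny}
if it is $\Delta^{-\omega(1)}$. We use the Local Lemma in the following form:
events of tiny probability can be avoided simultaneously if each depends on
$\Delta^{O(1)}$ members of a family of independent random variables, and each
variable affects $\Delta^{O(1)}$ events.

A {\bf $k$-system} is a finite set $E$ covered by two families of $k$-element
subsets, {\bf blocks} and {\bf clusters}, where members of the same family are
disjoint. An element is {\bf free} if it lies in no cluster, a {\bf dummy} if it
lies in no block, and {\bf bound} otherwise. We view the blocks and clusters as
the nodes of a bipartite multigraph. Its edges are the bound elements, and the
free elements and dummies are pendant edges.

A cluster is {\bf loose} if it contains a dummy and {\bf tight} otherwise. Let
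$\tau(S)$ be the number of tight clusters that meet $S$. A {\bf $k'$-subsystem} is
a subset of $E$ with exactly $k'$ elements in each block and each cluster.

\begin{lemma}\label{round}
Let $E$ be a $k$-system with $k\le3\Delta$. Let $\ell^{-50}\le\theta\le2/3$ with
$\theta k$ an integer, and let $x:E\to[0.9\theta,1.1\theta]$ have sum $\theta k$ on
each block and cluster. Suppose we are given
\begin{itemize}
\item {\bf weights}: functions $w:E\to[0,1]$, each supported on at most
$\Delta^{10}$ free elements, with each element in at most $\Delta^{10}$ supports;
\item {\bf test sets}: sets $S$ of bound elements, with positive numbers $n_S$ such
that $|S|\le n_S\le\Delta$ and $\sum_{S\ni e}1/n_S\le\Delta^{-0.05}$ for each $e$.
\end{itemize}
Then there is a $\theta k$-subsystem $U$ such that, for all weights $w$ and test
sets $S$,
\begin{enumerate}
\item[(a)] $\big|w(U)-\sum_ew(e)x_e\big|\le\ell^2\big(1+\sqrt{\theta w(E)}\big)$;
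\item[(b)] $\big||U\cap S|-x(S)\big|\le4\tau(S)+\Delta^{-0.01}n_S$;
\item[(c)] at most $\tau(S)+2\theta n_S$ tight clusters of the system
$E\setminus U$ meet $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonempty test sets have $n_S\ge\Delta^{0.05}$, and each element lies in at most
$\Delta$ of them. Choose one {\bf special} dummy in each loose cluster, and put
$L=\lceil10/\theta\rceil$. We change $x$ within $[0,1]^E$, preserving the sum at
every node, until it is the indicator function of a set $U$.

\medskip\noindent{\it Stage 1: circulations.}
Initially all bound elements are {\bf live}. Let $E^*$ be the set of live edges
whose cluster is loose or has at least three live edges; this set only shrinks.
Call $S$ {\bf active} while $|S\cap E^*|\ge\Delta^{-0.02}n_S$. As long as there
are live edges, perform the first possible operation below.
\begin{enumerate}
\item[(i)] Retire a live edge that has an integral value or is the only live edge
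at some node.
\item[(ii)] Find a path of live edges whose inner nodes have exactly two live
edges each and include exactly $2L$ loose clusters. Retire its edges and call it
{\bf reserved}.
\item[(iii)] Change the values of the live edges, preserving the node sums and
$x(S\cap E^*)$ for every active $S$, until one value becomes integral.
\end{enumerate}
We check that (iii) is possible when (i) and (ii) are not. The live edges then form
a bipartite multigraph of minimum degree at least $2$. The changes that preserve
the node sums form a space whose dimension is its cycle rank $\mu\ge1$. Cutting at
the nodes of degree at least $3$ divides the multigraph into at most $3\mu$ paths
and cycles. Each contains $O(L)$ edges of $E^*$, as (ii) fails. So the number of
active sets is at most
$$\Delta^{0.02}\sum_{e\in E^*}\sum_{S\ni e}1/n_S\le\Delta^{-0.03}|E^*|<\mu,$$
and a suitable change exists.

At most two edges of each tight cluster leave $E^*$ while still live. We charge
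their changes in Stages 1 and 2 to an error of $2\tau(S)$. Apart from this, Stage 1
changes $x(S)$ by at most $\Delta^{-0.02}n_S$.

\medskip\noindent{\it Stage 2: cutting the reserved paths.}
Reserved paths share no edges and no inner nodes. Give the $i$th edge of such a
path the number $(-1)^ih_i$. Here $h_i$ starts at $0$, goes up by $1$ at each of
the first $L$ loose inner clusters, and goes down by $1$ at each of the last $L$.
Give the special dummies of these clusters the numbers $\pm1$ that make all node
sums zero. Add to $x$ either the largest or the smallest multiple of this vector
that keeps the path edges in $[0,1]$, at random with mean zero, independently for
different paths.

Each reserved path now has an integral edge, and the special dummies have values
in $[0.8\theta,1.2\theta]$. A path moves at most $4L$ edges at loose clusters, and
the edges it moves at tight clusters have been charged already. By Hoeffding's
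inequality and the Local Lemma, we may assume that each $x(S)$ changes by at most a
further $\Delta^{-0.01}n_S/4$.

The fractional edges now form a forest. Indeed, consider a cycle, and the first
time one of its edges was retired. Either that edge was integral, or the cycle
contains a whole reserved path. By total unimodularity we may also round each value
to a neighboring multiple of $\gamma=\Delta^{-20}$, keeping the node sums.

\medskip\noindent{\it Stage 3: rounding the forest.}
Root each tree at a node and process the nodes from the bottom up. When a node is
reached, each fractional element at it, other than its parent edge, will be the top
of a {\bf strand}. This is a descending path of fractional elements, ending in a
pendant one, in which consecutive values add up to $1$.

To {\bf merge} two strands with top values $a,b$, replace $(a,b)$ by
$(\min\{1,a+b\},\max\{0,a+b-1\})$ or by its reverse, preserving expectations, and
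propagate the change down both strands. One strand becomes integral and the other
{\bf survives}; if $a+b=1$, neither survives. At each node, take the strands in a
fixed order with the special dummy last, and merge each with the current survivor,
if there is one. Since the node sum is an integer, no strand is left at a root. At
any other node one strand is left, and we extend it by the parent edge.

The pair $(a,b)$ at a given merge does not depend on earlier outcomes, so the
outcomes are independent. The strand with value $a$ survives with probability
$a/(a+b)$ if $a+b<1$, and $(1-a)/(2-a-b)$ if $a+b>1$. This is at most
$\max\{b,1-b\}$. So it is always at most $1-\gamma$, and it is at most $1-\theta/4$
in a merge with a special dummy at its own cluster.

To make the process local, define the {\bf window} of a fractional element $e$.
Consider the sequence of merges in which $e$ would take part if its strand always
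survived. If $e$ lies in a tight cluster, keep only the merges at that cluster.
Otherwise cut the sequence as soon as the probability of surviving all of it is at
most $\gamma$. Let $\tilde x_e$ be the value of $e$, stopped at the end of its
window. It is determined by the outcomes in the window. Say that $e$ {\bf escapes}
if $\tilde x_e$ ends up fractional.

A window has at most $\Delta^{21}$ merges and passes $O(\ell/\theta)$ loose
clusters. Hence a strand never contains more than $h=O(\ell/\theta)$ elements whose
windows are still running. An element outside the tight clusters reaches each merge
of its window with probability more than $\gamma$. It follows that a merge lies in
at most $k+2h/\gamma$ windows. So the Local Lemma applies to events determined by
the $\tilde x_e$ on a support, on a test set, or on the special dummies of the
clusters meeting a test set. We need three estimates.

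First, at most two elements of a tight cluster escape, which costs another
$2\tau(S)$. Among the other elements, two that escape and have intersecting windows
lie on one strand, and each merge lies in at most $h$ of their windows. Thus any
$hr$ escaping elements include $r$ with pairwise disjoint windows, and the windows
of escaping pendant elements are always disjoint. Among $\Delta^{10}$ given
elements, the probability that $r=\lceil\ell\rceil$ with disjoint windows all escape
is at most $(\Delta^{10}\gamma)^r$, which is tiny.

Second, if a merge moves two free elements, then they move in opposite directions,
because the multigraph is bipartite. So $\prod_e\big(1+(e^{\lambda w(e)}-1)x_e\big)$
is a supermartingale for every real $\lambda$, and $w(U)$ obeys the Chernoff bounds.
The same holds for sums over dummies. By the first estimate, these sums differ from
their stopped versions by at most $\lceil\ell\rceil$, except with tiny probability.

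Third, for a test set $S$ put $M=\sum_{e\in S}\tilde x_e$ and
$Q=\sum_{e\in S}\tilde x_e(1-\tilde x_e)$. Let $q$ be the sum of the squared changes
of these $\tilde x_e$ in one merge. The change of $M$ has mean $0$, and the change of
$Q$ has mean $-\mathbb Eq$. Both changes are at most $\sqrt{2hq}\le2h$ in absolute
value. As $e^t\le1+t+t^2$ for $|t|\le1$, the process $\exp(\lambda M+10h\lambda^2Q)$
is a supermartingale for $|\lambda|\le1/(10h)$. Taking $\lambda=\pm\Delta^{-0.02}$
shows that $M$ changes by more than $\Delta^{-0.01}n_S/4$ only with tiny
probability.

By the Local Lemma, there is an outcome in which all the stopped sums are
concentrated and all the numbers of escapes are small. This gives (a) and (b). It
also gives (c), since a loose cluster stays loose in $E\setminus U$ unless its
special dummy enters $U$.
\end{proof}

\subsection{Splitting the graph}\label{s:split}

Let $G$ have maximum degree at most $\Delta$, and put $t=\lceil2\Delta^{0.6}\rceil$.
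Take a maximal family of vertex-disjoint copies of $K_{\Delta-t,\Delta-t}$ in $G$.
Let $A$ be a side of one of them and $B$ the opposite side. Let $W_A$ be the set of
vertices outside $B$ with at least $\Delta^{0.9}$ neighbors in $A$. Then
$|W_A|\le3\Delta^{0.7}$, and $W_A$ avoids all the chosen copies.

For each $w\in W_A$ in turn, choose if possible a set
$L_{A,w}\subseteq A\setminus N(w)$ of size $\lceil\Delta^{0.1}\rceil$, disjoint from
those chosen earlier. Let $B^+$ consist of $B$ and the vertices $w$ for which this
fails. Define $A^+$ symmetrically, and call $A^+\cup B^+$ a {\bf cluster} of $G$.

All but $4\Delta^{0.8}$ vertices of $A$ are adjacent to the whole of $B^+$. So
$|B^+|\le\Delta$, and each vertex of $B^+$ has at most $5\Delta^{0.8}$ neighbors
outside $A$. It follows that the clusters are disjoint and have at most $2\Delta$
vertices. If a cluster has exactly $2\Delta$ vertices, then at least
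$\Delta-5\Delta^{0.8}$ of them have degree $\Delta$ and neighborhood $B^+$.

\begin{proposition}\label{prop}
Put $\eta=\eps/100$ and $c=\eta^2$. Let $\Delta$ be large, and let $k$ be even with
$2\Delta-2\Delta^{1/3}\le k\le2\Delta+2$. Suppose that each cluster has at most $k$
vertices, and that each vertex has neighbors in at most $c\Delta$ clusters with
exactly $k$ vertices. Then $G$ is strongly $k$-colorable.
\end{proposition}

Theorem \ref{main} follows. For (1) take $k=2\Delta+2$. For (2) take $k=2\Delta$:
there are at most $c\Delta$ clusters of size $k$ if $n\le c\Delta^2$, and none under
the second hypothesis. In (3) there are no clusters at all.

To prove the proposition, pad $G$ with isolated vertices and fix the blocks. Fill
each cluster up to size $k$ with dummies, which gives a $k$-system $E$.

We use Vinogradov's theorem with prescribed proportions: for any nonempty open
convex subset $\Omega$ of $\{(a,b):a,b>0,\ a+b<1\}$, every large odd $N$ is a sum of
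three primes $p_1+p_2+p_3$ with $(p_1/N,p_2/N)\in\Omega$. (This is a special case of
the unconditional results of \cite{GT}.) Taking $N=k+3$, we write
$k=\kappa_1+\kappa_2+\kappa_3$, where each $\kappa_i+1$ is prime and the numbers
$\theta_i=\kappa_i/k$ satisfy
$$\eta<\theta_1<2\eta,\qquad 0.4<\theta_2,\theta_3<0.6 .$$

Let $\Gamma$ be the subgraph induced by the free vertices. From now on $N(u)$ is the
neighborhood in $\Gamma$. Put $\rho=\delta\eps\eta^2/10$. For $w_0\in N(u)$ let
$$R(u,w_0)=\{w\in N(u):|N(w)\setminus N(w_0)|\ge\rho\Delta\}.$$
Call $u$ {\bf rough} if $N(u)\ne\emptyset$ and $|R(u,w_0)|\ge\rho\Delta$ for all
$w_0\in N(u)$. For $z\in N(v)$ let
\begin{align*}
T(v,z)&=\{u\in N(z):u\mbox{ is rough and }|N(u)\cap N(v)|<\Delta^{0.995}\},\\
T(v)&=\{z\in N(v):|T(v,z)|\ge\rho\Delta\}.
\end{align*}
Call $v$ {\bf spread} if $|T(v)|\ge\rho\Delta$.

Call an edge $uv$ of $\Gamma$ {\bf heavy} if
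$|N(u)|,|N(v)|\ge\Delta-\Delta^{0.6}/2$. Since $\Gamma$ contains no
$K_{\Delta-t,\Delta-t}$, K\"onig's theorem gives for each heavy edge
$\lceil\Delta^{0.6}\rceil$ pairs $(a,b)\in N(v)\times N(u)$ with $a\not\sim b$
(possibly $a=b$), with distinct first members and distinct second members. Fix them
and call them the {\bf witnesses} of $uv$.

\medskip\noindent{\it Claim.} There is a partition of $E$ into $\kappa_i$-subsystems
$U_i$, $i=1,2,3$, with the following properties, where
$e_i(u)=|N(u)\cap U_i|-\theta_i|N(u)|$.
\begin{enumerate}
\item[(P1)] Every degree in $G[U_i\cap V(G)]$, and $|A\cap U_i|$ for every side $A$,
is at most $(1+\eps)\kappa_i/2$. Every $L_{A,w}$ meets $U_i$.
\item[(P2)] For free $u$ we have $|e_i(u)|\le\ell^3\sqrt\Delta$. If
$|N(u)\cap N(v)|\ge\Delta^{0.995}$, then $|N(u)\cap N(v)\cap U_i|\ge\Delta^{0.994}$.
\item[(P3)] Every heavy edge has at least $\Delta^{0.55}$ witnesses with both members
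in $U_i$.
\item[(P4)] For every spread $v$ there is a family of at least $\Delta^3\ell^{-100}$
walks $vzuw$ in $\Gamma$, with $z,u,w\in U_i$, over which the average of
$e_i(u)+e_i(w)$ is at most $-\ell^{-8}\sqrt\Delta$.
\end{enumerate}

\noindent{\it Proof of Claim.}
In Steps 1 and 3 we remove five subsystems in succession by Lemma \ref{round}. The
weights and test sets are always restricted to the elements not yet removed.

The test sets are the sets $L_{A,w}$ with $n_S=|L_{A,w}|$, the sides with
$n_S=\Delta$, and sets $S_v$, $v\in V(G)$, with $n_S=\Delta$. Here $S_v$ consists of
the bound neighbors of $v$ in $G$, omitting $B^+$ if $v\in A^+$ and $A^+$ if
$v\in B^+$. Then $\sum_{S\ni e}1/n_S\le\Delta^{-0.1}+6\Delta^{-0.2}$, as required.

The weights include the indicator functions of all the sets $N(u)$, $N(u)\cap N(v)$,
$R(u,w_0)$, $T(v,z)$ and $T(v)$. In addition, before each removal we group the
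witnesses of each heavy edge according to where their members have been placed so
far. For each group we include its set of unplaced first members and its set of
unplaced second members.

\medskip\noindent{\it Step 1: three small samples.}
Let $\pi k=\lceil k\ell^{-30}\rceil$. Using constant functions $x$, remove three
$\pi k$-subsystems $P_1,P_2,P_3$, and let $E'$ be the rest. We shall have
$P_i\subseteq U_i$. By (a),
\begin{equation}\label{probe}
|N(u)\cap P_i|=\pi|N(u)|\pm O(\ell^{-13}\sqrt\Delta).
\end{equation}

\noindent{\it Step 2: a random perturbation.}
Let $m=\lceil\ell^5\rceil$. For this step only, divide $E'$ into subsystems with
block sizes in $[m,2m)$. To do so, halve repeatedly, as evenly as possible, by Lemma
\ref{round} with the weights $1_{N(u)}$ and no test sets. Halving a $k'$-system
changes the ratio of the size of $N(u)$ to the block size by $O(\ell^2/\sqrt{k'})$.
So each final $m'$-subsystem contains at most $(1/2+o(1))m'$ vertices of any $N(u)$.

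By K\"onig's edge-coloring theorem, color each $m'$-subsystem with $m'$ colors so
that every node sees all of them. Consider the maximal two-colored paths that start
at a free element. Each ends at another pendant element. A free element starts $m'-1$
of them, and those of their other ends that are free have distinct colors. For each
such path $\omega$, let $g_\omega$ be the function that alternates between $1$ and
$-1$ along it. With independent random signs, put
$$y=m^{-2}\sum_\omega\pm g_\omega .$$
Then $y$ has sum zero at every node, and $|y|\le2/m$ everywhere.

For a function $h$ on the free vertices, let $\|h\|^2=\sum_\omega(g_\omega\cdot h)^2$.
Each vertex of $(N(w)\setminus N(w_0))\cap E'$ starts at least $m/3$ paths that end
outside $N(w)$. Hence $\|1_{N(w)}-1_{N(w_0)}\|^2\ge\rho m\Delta/4$ for
$w\in R(u,w_0)$. For rough $u$, let $w_u$ be a vertex $w\in N(u)$ that minimizes
$\|1_{N(u)}+1_{N(w)}\|$. By the triangle inequality, for each $w\in R(u,w_u)$ the sum
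$$Y_{uw}=y(N(u))+y(N(w))$$
has standard deviation at least $4\sigma$, where
$\sigma=m^{-2}\sqrt{\rho m\Delta}/16=\Theta(\ell^{-7.5}\sqrt\Delta)$. By symmetry and
the Paley--Zygmund inequality, each of the events $Y_{uw}\ge2\sigma$ and
$Y_{uw}\le-2\sigma$ has probability at least $3/32$.

Fix $i$ and a spread vertex $v$. Let $\cQ$ be the set of walks $vzuw$ with
$z\in T(v)$, $u\in T(v,z)$, $w\in R(u,w_u)$ and $z,u,w\in P_i$. Then
$|\cQ|\ge(\rho\pi\Delta/2)^3$. Let $\varphi$ be the average of $1_{N(u)}+1_{N(w)}$
over $\cQ$. Given $u$, there are fewer than $\Delta^{0.995}$ choices for $z$. So
$\varphi\le2\Delta^{2.995}/|\cQ|\le\Delta^{-0.004}$ everywhere, while
$\varphi(E)\le2\Delta$.

Let $\psi$ equal $0$ up to $\sigma$, equal $1$ from $2\sigma$ on, and be linear in
between. Put $s_1=-1$ and $s_2=s_3=1$. The average of $\psi(s_iY_{uw})$ over $\cQ$
has mean at least $3/32$. Changing the sign of a path with ends $a,b$ changes this
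average by at most $2m^{-2}(\varphi(a)+\varphi(b))/\sigma$. The squares of these
bounds add up to $O(\Delta^{-0.004})$. By the bounded differences inequality, the
average is below $1/20$ only with tiny probability. By Hoeffding's inequality,
$|y(N(u))|>\sqrt\Delta$ also has tiny probability.

By the Local Lemma, fix $y$ so that none of these events occurs. Then each $\cQ$ has
a subfamily $\cQ'$ of at least $|\cQ|/20$ walks with $s_iY_{uw}\ge\sigma$. Let
$\varphi'\le20\varphi$ be the average of $1_{N(u)}+1_{N(w)}$ over $\cQ'$, so that
$s_i(\varphi'\cdot y)\ge\sigma$.

\medskip\noindent{\it Step 3: the main division.}
Add all the functions $\Delta^{0.003}\varphi'$ to the weights. Remove from $E'$ a
$(\kappa_1-\pi k)$-subsystem $U_1'$, using $x=\theta+y$ with
$\theta=(\theta_1-\pi)/(1-3\pi)$. From what is left, remove a
$(\kappa_2-\pi k)$-subsystem $U_2'$, using a constant $x$. Let $U_3'$ be the rest,
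and put $U_i=P_i\cup U_i'$.

We verify (P1). By (c), we have $\tau(S_v)\le(c+o(1))\Delta$ in the first four
removals and $\tau(S_v)\le(c+4\eta+o(1))\Delta$ in the fifth. By (b),
$|S_v\cap U_i|$ exceeds $\theta_i|S_v|$ by at most $17c\Delta$ for $i=1$, and by at
most $(21c+16\eta)\Delta$ for $i=2,3$. These errors are below $\eps\kappa_i/4$. A
side or a set $L_{A,w}$ meets only one cluster, so a proportion $\theta_i+o(1)$ of it
lies in $U_i$. Together with (P2), this gives (P1).

Property (P2) follows from (a), since $|y|=o(1)$ and $|y(N(u))|\le\sqrt\Delta$.

For (P3), note that almost all witnesses of a heavy edge have both members unplaced
just before $P_i$ is chosen. At least $\pi\Delta^{0.6}/2$ of these get their first
member in $P_i$. Either half of them also get their second member in $P_i$, or half
of them have it unplaced. In the latter case a proportion $\theta_i+o(1)$ of those
second members later enters $U_i'$.

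For (P4), the average of $e_i(u)+e_i(w)$ over $\cQ'$ is
$\varphi'(U_i)-\theta_i\varphi'(E)$. By (\ref{probe}), Step 1 contributes
$O(\ell^{-13}\sqrt\Delta)=o(\sigma)$ to it. By (a), the rounding in Step 3
contributes $O(\ell^2\Delta^{0.4985})=o(\sigma)$. The perturbation adds
$\varphi'\cdot y$ to $U_1'$ and subtracts the same amount from the rest, which is
shared between $U_2'$ and $U_3'$ in proportions at least $0.39$. So the average is at
most $-\sigma/3$. This proves the Claim.

\subsection{Coloring the three parts}\label{s:cases}

Fix $i$, and put $U=U_i\cap V(G)$, $\kappa=\kappa_i$ and $d=\kappa/2$. We show that
$G[U]$ is essential. Otherwise it contains a critical graph $H$. By (P1) and
(\ref{ore}), all degrees in $H$ lie between $(1-\eps)d$ and $(1+\eps)d$. There are
three cases.

\medskip\noindent{\bf Case 1: $H$ meets a cluster $K=A^+\cup B^+$.}
Say $H$ has a vertex in $A^+$. It has at least $(1-2\eps)d$ $H$-neighbors in $B$, and
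each of these has at least $(1-2\eps)d$ $H$-neighbors in $A$. So
$(A\cap V(H),B\cap V(H))$ is a dense pair. Lemma \ref{dense} gives a complete
bipartite graph with sides $A'\subseteq A\cup W_B$ and $B'\subseteq B\cup W_A$, where
$|A'|+|B'|>\kappa$.

For each $w\in B'\setminus K$, pick a vertex of $L_{A,w}\cap U$. It lies in $K$. It is
not in $A'$, since it is not adjacent to $w$, and it is not in $B'$, since it lies in
$A$. Do the same for the vertices of $A'\setminus K$. The picked vertices are
distinct, so $|U\cap K|\ge|A'|+|B'|>\kappa$. This is impossible, as $U_i$ is a
$\kappa$-subsystem.

\medskip
In the remaining cases $H\subseteq\Gamma$. Put $J=\ell^4\sqrt\Delta$. By (P2), every
free vertex $u$ has $|N(u)\cap U|\le d+J$. By (\ref{ore}), every vertex of $H$ has
degree at least $d-J$ in $H$. So at most $2J$ of its edges in $\Gamma$ to $U$ are
missing from $H$. By (P2) again, every edge of $H$ is heavy.

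\medskip\noindent{\bf Case 2: $H\subseteq\Gamma$ has a dense pair.}
Take $A',B'$ from Lemma \ref{dense}, and let $u\in A'$ and $v\in B'$. Both sides have
at most $d+J$ vertices, and so both have at least $d-J$. Thus $A'$ omits at most $2J$
vertices of $N(v)\cap U$, and $B'$ omits at most $2J$ vertices of $N(u)\cap U$. By
(P3), some witness of $uv$ lies in $A'\times B'$. But a witness is a nonadjacent
pair, a contradiction.

\medskip\noindent{\bf Case 3: $H\subseteq\Gamma$ has no dense pair.}
Every vertex $u$ of $H$ is rough. Indeed, if $|R(u,w_0)|<\rho\Delta$, then
$N_H(u)\times(N(w_0)\cap V(H))$ contains at least $(d-J-\rho\Delta)^2$ adjacent
pairs, which gives a dense pair.

Take $v$ and the $\delta\kappa^2>2\rho\Delta^2$ walks $vzu$ given by Lemma
\ref{sparse}. Each of them has $|N(u)\cap N(v)|<\Delta^{0.995}$, since otherwise (P2)
gives $u$ and $v$ at least $\Delta^{0.994}-4J>\kappa^{0.99}$ common neighbors in $H$.
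So $u\in T(v,z)$ for each of these walks, and hence $v$ is spread.

Consider the family of walks $vzuw$ from (P4). At most $6J\Delta^2$ of them use an
edge outside $H$, and these have $e_i(u)+e_i(w)\ge-2J$. By (\ref{ore}), the others
have
$$e_i(u)+e_i(w)>\kappa-2\theta_i\Delta\ge-2\Delta^{1/3}.$$
So the average over the family is at least $-2\Delta^{1/3}-12\ell^{108}$. This
contradicts (P4).

\medskip
Thus each of the three parts is essential. By Lemma \ref{color}, the $i$th part has a
strong coloring with $\kappa_i$ colors. Using disjoint sets of colors on the three
parts gives a strong coloring of $G$ with $k$ colors. This proves Proposition
\ref{prop} and Theorem \ref{main}.\hfill$\blacksquare$

\section{Concluding Remarks}

The theorem of \cite{AM} can be read as a minimum degree condition for a triangle
factor in a tripartite graph. Applying Theorem \ref{main} and the monotonicity result
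of \cite{F} to the multipartite complement extends this to a linear number of parts,
and at the cost of one more neighbor to any number of parts.

\begin{corollary}
There are constants $c_0>0$ and $N_0$ such that the following holds. Let $G$ be an
$r$-partite graph with parts of size $N\ge N_0$. If $r\le c_0N$ and the minimum degree
is at least $(r-3/2)N$, then $G$ has a $K_r$-factor. For arbitrary $r$, minimum degree
at least $(r-3/2)N+1$ suffices.
\end{corollary}

We have not proved the full conjecture. The argument needs $\Delta$ to be large, and
for general graphs it uses two extra colors. By Proposition \ref{prop}, a
counterexample with large $\Delta$ must have a vertex with neighbors in more than
$c\Delta$ clusters of exactly $2\Delta$ vertices. Copies of $K_{\Delta,\Delta}$ with
one edge removed are the simplest such clusters. They have no room for a dummy, and the
term $4\tau(S)$ in Lemma \ref{round} is then too large to control the degree of that
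vertex. This is the only place where the two extra colors are used.

\begin{thebibliography}{99}

\bibitem{ABZ} R. Aharoni, E. Berger and R. Ziv, Independent systems of
representatives in weighted graphs. {\it Combinatorica} {\bf 27} (2007), 253--267.

\bibitem{A} N. Alon, The strong chromatic number of a graph. {\it Random Structures
Algorithms} {\bf 3} (1992), 1--7.

\bibitem{AT} N. Alon and M. Tarsi, Colorings and orientations of graphs.
{\it Combinatorica} {\bf 12} (1992), 125--134.

\bibitem{AM} M. Axenovich and R. Martin, On the strong chromatic number of graphs.
{\it SIAM J. Discrete Math.} {\bf 20} (2006), 741--747; arXiv:1605.06574.

\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems. {\it Discrete Appl.
Math.} {\bf 3} (1981), 1--8.

\bibitem{F} M. Fellows, Transversals of vertex partitions in graphs. {\it SIAM J.
Discrete Math.} {\bf 3} (1990), 206--215.

\bibitem{FS} H. Fleischner and M. Stiebitz, A solution to a colouring problem of
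P. Erd\H{o}s. {\it Discrete Math.} {\bf 101} (1992), 39--48.

\bibitem{GKPS} R. Gandhi, S. Khuller, S. Parthasarathy and A. Srinivasan, Dependent
rounding and its applications to approximation algorithms. {\it J. ACM} {\bf 53}
(2006), 324--360.

\bibitem{GM} G. Georgiev and O. Mathieu, Cat\'egorie de fusion pour les groupes de
Chevalley. {\it C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 315} (1992), 659--662.

\bibitem{G} D. G. Glynn, The conjectures of Alon--Tarsi and Rota in dimension prime
minus one. {\it SIAM J. Discrete Math.} {\bf 24} (2010), 394--399.

\bibitem{GT} B. Green and T. Tao, Linear equations in primes. {\it Ann. of Math.}
{\bf 171} (2010), 1753--1850.

\bibitem{H1} P. E. Haxell, On the strong chromatic number. {\it Combin. Probab.
Comput.} {\bf 13} (2004), 857--865.

\bibitem{H2} P. E. Haxell, An improved bound for the strong chromatic number.
{\it J. Graph Theory} {\bf 58} (2008), 148--158.

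\bibitem{HW} P. Haxell and R. Wdowinski, Degree criteria and stability for
independent transversals. arXiv:2305.10595.

\bibitem{J} J. C. Jantzen, {\it Representations of Algebraic Groups}, 2nd ed.
American Mathematical Society, Providence, 2003.

\bibitem{JJM} A. Johansson, R. Johansson and K. Markstr\"om, Factors of $r$-partite
graphs and bounds for the strong chromatic number. {\it Ars Combin.} {\bf 95} (2010),
277--287.

\bibitem{LS} A. Lo and N. Sanhueza-Matamala, An asymptotic bound for the strong
chromatic number. {\it Combin. Probab. Comput.} {\bf 28} (2019), 768--776.

\bibitem{Z} X. Zhang, An Ore-type degree condition for packing independent
transversals. arXiv:2612.00775.

\end{thebibliography}
\end{document}
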